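\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Norm}{\mathfrak{N}}
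\newcommand{\ONE}{\mathbf{1}}
\newcommand{\lap}{\lessapprox}
\newcommand{\leg}[2]{\genfrac{(}{)}{}{}{#1}{#2}}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\title{The Independence of Two Spins of a Prime Ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a cyclic number field of degree $n\geq 10^6$, and let $\sigma$ and $\tau\neq\sigma^{\pm1}$ be generators of its Galois group. We prove unconditionally, with a power saving, that the spins of a prime ideal with respect to $\sigma$ and $\tau$ are independent. For these fields this answers a question of Friedlander, Iwaniec, Mazur, and Rubin, which Koymans and Milovic had answered under a conjecture on character sums modulo $q$ of length $q^{1/(2n)}$. We deduce unconditional density statements for the ramified primes studied by Chan, McMeekin, and Milovic. The proof multiplies many short character sums together along closed walks, so that the large prime factors of their conductors cancel.
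\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Throughout, $K/\QQ$ is a Galois extension of degree $n\geq3$ with cyclic group $G$ and ring of integers $\OO$, and $\Norm$ is the absolute norm. We write $\alpha\succ0$ if $\alpha$ is positive at every real place. Fix a positive multiple $f$ of $8$ and an element $\rho\in\OO$ prime to $f$. Let $\CC$ be the ray class of ideals $\aaa$ having a generator $\alpha\succ0$ with $\alpha\equiv\rho\bmod f$. The \emph{spin} of $\aaa\in\CC$ with respect to a non-trivial $\sigma\in G$ is the quadratic residue symbol
\[
\spin(\aaa,\sigma)=\leg{\alpha}{\sigma\alpha}.
\]

Friedlander, Iwaniec, Mazur, and Rubin \cite{FIMR} introduced spins for totally real $K$ in which totally positive units are squares. Their work rests on Conjecture~$C_\eta$, which predicts a power saving in sums of a real non-principal character modulo $q$ over arbitrary intervals of length $q^\eta$. Burgess's inequality \cite{Burgess} gives this for $\eta>1/4$. For smaller $\eta$ it is not known even under the Grand Riemann Hypothesis. Assuming $C_{1/n}$, Friedlander et al.\ showed that $\spin(\pp,\sigma)$ is equidistributed over prime ideals when $\sigma$ generates $G$. In \cite[Section~11]{FIMR} they asked for the joint distribution of two spins, in particular those for $\sigma$ and $\sigma^2$. The pair $\sigma,\sigma^{-1}$ must be excluded, since reciprocity ties those two spins together.

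Koymans and Milovic \cite{KM} proved that $k$ spins are independent, apart from these relations, if $C_{1/(kn)}$ holds. Chan, McMeekin, and Milovic \cite{CMM} built on this to compute the density of primes $p$ of residue degree one in a field $K(p)$ in which $p$ ramifies. Their formula is conditional as soon as two independent spins are involved, that is, for $n>3$. Our main result removes the conjecture for two spins when the degree is large.

\begin{thm}\label{thm:two}
Suppose that $n\geq10^6$, and let $\sigma,\tau$ be generators of $G$ with $\tau\neq\sigma^{\pm1}$. There is $\theta=\theta(n)>0$ such that
\[
\sum_{\substack{\pp\in\CC\\ \Norm(\pp)\leq x}}\spin(\pp,\sigma)\spin(\pp,\tau)\ll_{K,\CC}x^{1-\theta}.
\]
The pair $(\spin(\pp,\sigma),\spin(\pp,\tau))$ takes each value in $\{\pm1\}^2$ with density $1/4$ among the prime ideals of $\CC$.
\end{thm}

Nothing is assumed about the signature, units, or class number of $K$. For odd $n$ the theorem covers the pair $\sigma,\sigma^2$, and for prime $n$ it covers all pairs not tied by reciprocity. Its last assertion also needs the following estimate, which is a much simpler case of the same argument.

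\begin{thm}\label{thm:one}
For every $n\geq3$ and every generator $\sigma$ of $G$, the sum of $\spin(\pp,\sigma)$ over $\pp\in\CC$ with $\Norm(\pp)\leq x$ is $O_{K,\CC}(x^{1-\theta})$, with $\theta=\theta(n)>0$.
\end{thm}

In large degree, independence of pairs controls most longer tuples as well. For a $k$-tuple $\boldsymbol\sigma$ of generators, let $D_x(\boldsymbol\sigma)$ be the $\ell^1$ distance from the uniform distribution on $\{\pm1\}^k$ to the distribution of $(\spin(\pp,\sigma_i))_{i\leq k}$ over $\pp\in\CC$ with $\Norm(\pp)\leq x$.

\begin{cor}\label{cor:tuples}
If $n\geq10^6$ and $k\geq1$, then
\[
\limsup_{x\to\infty}\frac1{\phi(n)^k}\sum_{\boldsymbol\sigma}D_x(\boldsymbol\sigma)^2\leq\frac{2^{k+1}}{\phi(n)}.
\]
\end{cor}

Next suppose, as in \cite{CMM}, that $n$ and the narrow class number of $K$ are odd. For $\pp$ above an odd prime $p$ that splits completely in $K$, let $K(\pp)$ be the quadratic extension of $K$ in the narrow ray class field modulo $\pp$. Let $K(p)$ be the compositum of the fields $K(\pp)$ with $\pp\mid p$. Let $F$ be the set of such $p$ that have residue degree one in $K(p)$. It lies in the set $R$ of those $p$ for which $\spin(\pp,\sigma)=\spin(\pp,\sigma^{-1})$ for all $\sigma\neq1$. The set $R$ is governed by the Chebotarev Density Theorem, and Conjecture~$C_\eta$ enters \cite{CMM} only through the density of $F$ in $R$.

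\begin{cor}\label{cor:ramified}
Suppose that $n\geq10^6$ and that $n$ and the narrow class number are odd.
\begin{enumerate}
\item For $\sigma,\tau$ as in Theorem~\ref{thm:two}, the prime $\pp$ splits completely in $K(\sigma\pp)K(\tau\pp)$ for a quarter of the completely split primes $p$, and for a quarter of those in $R$.
\item The upper density of $F$ in $R$ is at most $2/(\phi(n)+2)$.
\end{enumerate}
\end{cor}

We now describe the proof. The main task is to sum a product of two spins over elements $\alpha$ of size $X$. On a line $\alpha+tu$, $t\in\ZZ$, this product is essentially a shifted Dirichlet character in $t$, as observed in \cite{FIMR,KM} for $u=1$. The line has about $X$ points, while the conductor is about $X^{2n}$. There are three steps.

First, by using many directions $u$, we show that cancellation on a positive proportion of the lines is enough (Section~\ref{sec:sums}). Second, we find a usable class of lines. The $q$-van der Corput method of Heath-Brown \cite{HB} and Graham--Ringrose \cite{GR} needs every prime factor of the conductor to be below $X$, and we cannot produce such lines. We ask only that slightly more than half of the conductor, in logarithmic size, consist of such primes, and that all other primes be somewhat below $X^{n/2}$. The large primes can then be cancelled around closed walks (Section~\ref{sec:walks}). The initial Cauchy--Schwarz step and the use of walks are borrowed from the refutation of XOR formulas of odd arity \cite{AOW,GKM}.

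Third, we show that these lines exist (Section~\ref{sec:weight}). There are only $X^{n-1}$ lines in a given direction, so congruence conditions alone cannot supply a smooth divisor larger than $X^n$. We use a dispersion argument with lattices, of the kind used by Maynard \cite{Maynard} for incomplete norm forms. It shows that the missing smooth factor occurs with probability bounded below independently of $n$, whereas an oversized prime occurs with probability $O(1/n)$.

This comparison is the reason for the hypothesis $n\geq10^6$. We have not optimized that bound, but the argument does not reach small degrees. Nor does it treat a prescribed triple of spins. In particular, the exact density formula of \cite{CMM} remains conditional here.

Finally, some examples. Theorem~\ref{thm:two} applies to $\QQ(\zeta_p)$ for every prime $p>10^6$. Corollary~\ref{cor:ramified} applies to the real subfield of $\QQ(\zeta_{2n+1})$ when $n\geq10^6$ and $(n-1)/2$, $n$, $2n+1$ are all prime, by a theorem of Estes \cite{Estes}.

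\section{The Spin of Ideals}\label{sec:spin}

A prime ideal is \emph{split} if it lies over a rational prime that splits completely. We recall that for odd $\alpha,\beta\succ0$ the symbols $\leg\alpha\beta$ and $\leg\beta\alpha$ differ by a sign depending only on $\alpha,\beta$ modulo $8$, and that they agree if $\alpha\equiv1\bmod8$ \cite[Section~2]{FIMR}. To include non-principal ideals, we prove Theorems~\ref{thm:two} and~\ref{thm:one} in the following generality. The introduction is the case $\cc=\OO$.

\begin{defn}\label{defn:spin}
Let $f,\rho$ be as above, and let $\cc$ be an ideal prime to $f$ and to $\gamma\cc$ for all $\gamma\in G\setminus\{1\}$. Let $\CC$ be the narrow ray class of ideals $\aaa$ such that $\aaa\cc=(\alpha)$ with $\alpha\succ0$ and $\alpha\equiv\rho\bmod f$. Put $\spin(\aaa,\sigma)=\leg{\alpha}{\sigma\alpha}$.
\end{defn}

Two choices of $\alpha$ differ by a totally positive unit congruent to $1$ modulo $8$, so the spin is well defined by reciprocity.

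\subsection{Known Results}
We use Weil's bound $|\sum_{t\in\FF_p}\leg{P(t)}p|\leq\sqrt p\deg P$, for odd $p$ and $P\in\FF_p[t]$ with a root of odd multiplicity. We also use the following form of Vinogradov's method.

\begin{prop}[{\cite[Proposition~5.2]{FIMR}; see also \cite[Section~2]{KM}}]\label{prop:sieve}
Let $0<\theta_1,\theta_2<1$ and $|s_\aaa|\leq1$. Suppose that for every $\epsilon>0$,
\begin{align}
\sum_{\Norm(\aaa)\leq x,\ \mm\mid\aaa}s_\aaa&\ll x^{1-\theta_1+\epsilon},\label{eq:typeI}\\
\sum_{\Norm(\aaa)\leq x}\sum_{\Norm(\bb)\leq y}v_\aaa w_\bb s_{\aaa\bb}&\ll(x^{-\theta_2}+y^{-\theta_2})(xy)^{1+\epsilon},\label{eq:typeII}
\end{align}
uniformly in $\mm$ and in $|v_\aaa|,|w_\bb|\leq1$. Then $\sum_{\Norm(\pp)\leq x}s_\pp\ll x^{1-\theta_1\theta_2/(2+\theta_2)+\epsilon}$.
\end{prop}

\subsection{The Main Estimate}
Fix generators $\sigma_1,\dots,\sigma_\ell$ of $G$. We assume that either $\ell=1$, or else $\ell=2$, $\sigma_2\neq\sigma_1^{\pm1}$ and $n\geq10^6$. Put
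\[
[\alpha]=\prod_{i=1}^{\ell}\leg{\sigma_i\alpha}{\alpha}
\]
for odd $\alpha\succ0$, and $[\alpha]=0$ for other $\alpha\in\OO$. This is the product of the spins for the $\sigma_i^{-1}$. Fix an integral basis $\omega_1,\dots,\omega_n$. It identifies $\OO$ with $\ZZ^n$ and defines a Euclidean length $|\alpha|$.

\begin{thm}\label{thm:linear}
There is $\vartheta=\vartheta(n)\in(0,1)$ such that, for all $X\geq1$, all convex sets $\Omega\subset\{|\alpha|\leq X\}$, all integers $q\geq1$, and all $\alpha_0\in\OO$,
\[
\sum_{\alpha\in\Omega,\ \alpha\equiv\alpha_0\bmod q}[\alpha]\ll_K X^{n-\vartheta}.
\]
\end{thm}

The proof ends in Section~\ref{sec:boxes}, and the following conventions hold until then. We take $X$ large and put $Y=X^{\epsilon_0}$, where $\epsilon_0>0$ is sufficiently small in terms of $n$. We write $A\lap B$ if $A\ll_K Y^{C}B$ with $C$ depending only on $n$. This notation absorbs logarithms and divisor functions. The letter $\delta$ denotes a positive number that depends only on $n$ and may change from line to line. Neither $C$ nor $\delta$ depends on $\epsilon_0$.

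The theorem is trivial for $q>Y$, so assume that $q\leq Y$. Let $g(\alpha)$ be $[\alpha]$ if $\alpha\in\Omega$ and $\alpha\equiv\alpha_0\bmod q$, and $0$ otherwise.

\subsection{Spin Along a Line}
Let $\MM=\ZZ\omega_2+\dots+\ZZ\omega_n$. Fix a direction $u\in\omega_1+\MM$ with $|u|\leq Y$, so that $\OO=\ZZ u\oplus\MM$. All estimates will be uniform in $u$. Define
\begin{equation}\label{eq:Delta}
\Delta_i\alpha=u\,\sigma_i(\alpha)-\sigma_i(u)\,\alpha=u\,\sigma_i(u)\bigl(\sigma_i(\alpha/u)-\alpha/u\bigr).
\end{equation}
These maps are constant on each line $\alpha+\ZZ u$. The \emph{conjugates} of a linear map $L$ with values in $K$ are the maps $\gamma\circ L$ with $\gamma\in G$.

\begin{lem}\label{lem:Delta}
Each $\Delta_i$ is injective on $\MM$, and its image spans the hyperplane $\tr(\xi/(u\sigma_iu))=0$. The $\ell n$ conjugates of the $\Delta_i$ are pairwise non-proportional over $K$. No split prime $\pp\nmid u$ contains $\Delta_i\MM$.
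\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:Delta}, since $\sigma_i$ has fixed field $\QQ$. The conjugates are multiples of $\gamma\sigma_i(\alpha/u)-\gamma(\alpha/u)$. The unordered pairs $\{\gamma\sigma_i,\gamma\}$ are distinct, so the second assertion follows from the linear independence of automorphisms. For the third, note that $\Delta_i\MM=\Delta_i\OO$, and take $\alpha\in\pp$ with $\sigma_i\alpha\notin\pp$.
\end{proof}

\begin{lem}\label{lem:line}
Let $\alpha\in\OO\setminus\ZZ u$. There are an interval $I$ and a function $\psi:\ZZ\to\{0,\pm1\}$ of period $8q\Norm(u)^2$ such that, for all $t\in\ZZ$,
\[
g(\alpha+tu)=\ONE_I(t)\psi(t)\prod_{i=1}^{\ell}\ \prod_{\pp\mid\Delta_i\alpha,\ \pp\nmid2u}\leg{\alpha+tu}{\pp}^{v_\pp(\Delta_i\alpha)}.
\]
\end{lem}

\begin{proof}
Put $\xi=\alpha+tu$. The conditions $\xi\in\Omega$ and $\xi\succ0$ define the interval $I$. Oddness and the congruence modulo $q$ are absorbed into $\psi$. So let $\xi\succ0$ be odd, and write $\sigma=\sigma_i$ and $\Delta=\Delta_i\alpha=\Delta_i\xi$. By the product formula for Hilbert symbols,
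\[
\leg{\sigma\xi}{\xi}=\prod_\pp\varphi_\pp,\qquad\varphi_\pp=(u\Delta,\xi)_\pp\leg{\sigma\xi}{\pp}^{v_\pp(\xi)},
\]
where the last factor is omitted if $\pp\nmid\xi$.

Let $\pp\nmid2u$. If $\pp\nmid\xi$, then $\varphi_\pp=\leg{\xi}{\pp}^{v_\pp(\Delta)}$. If $\pp\mid\xi$, then $u\Delta\equiv u^2\sigma\xi\bmod\pp$, so $\varphi_\pp$ is $0$ when $\pp\mid\Delta$ and $1$ otherwise. These primes therefore give the stated product.

For $\pp\mid2$, the factor $\varphi_\pp$ depends only on $\xi\bmod8$. Finally let $\pp\mid u$ be odd. If $v_\pp(\xi)\leq v_\pp(u)$, then $\xi\bmod u\pp$ determines the valuation and square class of $\xi$ in $K_\pp$. If $v_\pp(\xi)>v_\pp(u)$, then either $\pp\mid\sigma\xi$ and $\varphi_\pp=0$, or $u\Delta\in u^2\sigma(\xi)(1+\pp\OO_\pp)$ and $\varphi_\pp=1$. Thus $\varphi_\pp$ depends only on $\xi\bmod\Norm(u)^2$.
\end{proof}

\section{Counting Lattice Points with Divisibility Conditions}\label{sec:lattice}

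Let $\Lambda$ be a Euclidean lattice of rank $r$, $2\leq r\leq n$, with successive minima $\lambda_1\leq\dots\leq\lambda_r$. Let $B(N)$ be the ball of radius $N$ in its real span. The lattice has a reduced basis $b_1,\dots,b_r$, with $b_1$ a shortest non-zero vector, in which the coordinates of any $v\in B(N)$ satisfy $v_j\ll N/\lambda_j$. Moreover $\det\Lambda\asymp\prod_j\lambda_j$ and
\begin{equation}\label{eq:ball}
\#(\Lambda\cap B(N))\asymp\prod_j\max(1,N/\lambda_j).
\end{equation}
Davenport's lemma \cite{Davenport} in these coordinates gives, for convex $\Omega'\subset B(N)$ and any $v_0$ in the span,
\begin{equation}\label{eq:Davenport}
\#(\Omega'\cap(v_0+\Lambda))=\frac{\vol\Omega'}{\det\Lambda}+O\Bigl(\max_{0\leq j<r}\frac{N^j}{\lambda_1\cdots\lambda_j}\Bigr).
\end{equation}

In this section we fix $\kappa,C>0$, on which implied constants may depend. We put $V=N^r/\det\Lambda$ and assume that $\lambda_r\leq NX^{-\kappa}$ and $V\leq X^C$. A \emph{form} is an injective homomorphism $L:\Lambda\to\OO$ with $|L(v)|\ll X^C$ on $\Lambda\cap B(N)$. The first lemma is the usual elimination argument of the geometric sieve.

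\begin{lem}\label{lem:gcd}
Let $L,L'$ be non-proportional forms. There are $O(VX^{-\kappa/2})$ vectors $v\in\Lambda\cap B(N)$ for which $L(v)$ and $L'(v)$ have a common ideal divisor $\fg$, prime to $L(b_1)$, whose norm is squarefree and at least $X^\kappa$.
\end{lem}

\begin{proof}
The coordinates of $v$ lie in a box of volume $O(V)$ with all sides $\gg X^\kappa$. The map $L''=L(b_1)L'-L'(b_1)L$ is non-zero and does not involve $v_1$. It vanishes at $O(VX^{-\kappa})$ points of the box. If $v_2,\dots,v_r$ are fixed with $L''(v)\neq0$, there are $O(X^{\kappa/2})$ choices of $\fg\mid L''(v)$. For each of them, the condition $\fg\mid L(v)$ determines $v_1$ modulo $\Norm(\fg)$.
\end{proof}

\begin{lem}\label{lem:level}
Let $L_1,\dots,L_s$, with $s\leq2$, be forms whose $sn$ conjugates are pairwise non-proportional. Let $\mathcal P$ be a set of split primes of norm at least $X^\kappa$, none of which contains any $L_i(\Lambda)$. Let $\mathcal A$ be the set of non-zero vectors lying in a convex subset of $B(N)$ and in a coset of $q'\Lambda$ in $\Lambda$, where $q'<X^\kappa$. Then
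\[
\sum_{\dd_1,\dots,\dd_s}\Bigl|\#\{v\in\mathcal A:\dd_i\mid L_i(v)\text{ for all }i\}-\frac{\#\mathcal A}{\Norm(\dd_1\cdots\dd_s)}\Bigr|\ll VX^{-\kappa/r},
\]
where the $\dd_i$ run over squarefree products of primes of $\mathcal P$ with $\Norm(\dd_1\cdots\dd_s)\leq VX^{-\kappa}$.
\end{lem}

\begin{proof}
Write $d=\Norm(\dd_1\cdots\dd_s)$. An ideal of norm $X^{O(1)}$ has $O(1)$ prime factors in $\mathcal P$. Hence there are $O(VX^{-\kappa})$ tuples, the sum of $1/d$ over them is $O(1)$, and each non-zero $v\in B(N)$ satisfies the divisibility conditions for $O(1)$ tuples.

Suppose first that $d$ is squarefree. The conditions then define a sublattice $\Lambda_\dd$ of index $d$, and $d$ is prime to $q'$. We are counting points of a coset of $q'\Lambda_\dd$. Put $N'=NX^{-\kappa/r}$. By \eqref{eq:ball}, the error in \eqref{eq:Davenport}, and that from omitting $0$, is
\[
\ll(N/N')^{r-1}\,\#(\Lambda_\dd\cap B(N')).
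\]
Separating the zero vector, we have
\[
\sum_\dd\#(\Lambda_\dd\cap B(N'))\ll VX^{-\kappa}+\#(\Lambda\cap B(N'))\ll VX^{-\kappa}.
\]
So the total error is $O(VX^{-\kappa/r})$. The case $d=1$ lets us express the main terms through $\#\mathcal A$.

For the other tuples, the main terms sum to $O(VX^{-\kappa})$. If $v$ is counted for such a tuple, then some $\pp\in\mathcal P$ divides both $L_i(v)$ and $\gamma L_j(v)$, with $(j,\gamma)\neq(i,1)$. Lemma~\ref{lem:gcd} bounds the number of these $v$ when $\pp\nmid L_i(b_1)$. There remain $O(1)$ primes $\pp$. For each of them, $\pp\mid L_i(v)$ determines one coordinate of $v$ modulo $\Norm(\pp)$ in terms of the others, which leaves $O(VX^{-\kappa})$ vectors.
\end{proof}

\section{A Weight on Lines}\label{sec:weight}

The lines in direction $u$ correspond to the elements $\beta\in\MM$. We construct a signed weight on them that has a positive mean, but is positive only where the conductor factors well.

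Choose an integer $m$ and pairwise disjoint intervals $[x_{i,l},y_{i,l}]\subset[0.1,0.55]$ of positive length, for $i\leq\ell$ and $l\leq m$, depending only on $n$. We require that, for each $i$, both $\sum_lx_{i,l}$ and $\sum_ly_{i,l}$ lie in
\begin{equation}\label{eq:sizes}
[n-1.2,\ n-1.1]\quad\text{if }\ell=1,\qquad[n/2-1.58,\ n/2-1.56]\quad\text{if }\ell=2.
\end{equation}
If $\ell=2$, we also require the intervals with $l\leq2$ to lie in $[0.52,0.55]$. Let $\mathcal P_{i,l}$ be the set of split principal primes with norm in $(X^{x_{i,l}},X^{y_{i,l}}]$. Let $\mathcal D_i$ be the set of products $\pp_1\cdots\pp_m$ with $\pp_l\in\mathcal P_{i,l}$, and put
\[
W_i(\xi)=\#\{\dd\in\mathcal D_i:\dd\mid\xi\},\qquad\mu_i=\sum_{\dd\in\mathcal D_i}\frac1{\Norm(\dd)}.
\]
The Chebotarev Density Theorem gives $\mu_i\asymp1$. For $\ell=2$, let $\mathcal R$ be the set of split primes with norm in $(X^{0.82},X^{0.99}]$, and $\mathcal Q$ the set of those with norm in $(X^3,X^{n/5}]$.

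A \emph{cell} is the set of non-zero $\beta\in\MM$ lying in a convex subset of $\{|\beta|\leq4XY\}$ and in a residue class modulo an integer $q'\leq Y$.

\begin{prop}\label{prop:weight}
There are a number $\mu\asymp1$ and a real function $\Phi\ll1$ on $\{\beta\in\MM:|\beta|\leq4XY\}$, with $\mu>0$ and $\Phi(0)=0$, having the following properties.
\begin{enumerate}
\item For every cell $\mathcal B$, we have $\sum_{\beta\in\mathcal B}(\Phi(\beta)-\mu)\lap X^{n-1-\delta}$.
\item If $\Phi(\beta)>0$, then each $\Delta_i\beta$ has a divisor in $\mathcal D_i$. If moreover $\ell=2$, then $\Delta_1\beta$ has at least four prime factors in $\mathcal R$, and $\Delta_2\beta$ has at least one in $\mathcal Q$.
\end{enumerate}
\end{prop}

For $\ell=1$ we take $\Phi(\beta)=W_1(\Delta_1\beta)$ and $\mu=\mu_1$, and apply Lemmas~\ref{lem:Delta} and~\ref{lem:level} with $\Lambda=\MM$ and $\kappa=0.01$. For the rest of the section, let $\ell=2$.

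\subsection{The Sieve Weights}
If $\xi\neq0$ has $j$ distinct prime factors in $\mathcal R$, put $Z(\xi)=\binom j4-4\binom j5$. Then $Z\leq1$, and $Z=0$ for $j<4$. Expand $Z$ as a sum over squarefree divisors $\ee$, and replace each condition $\ee\mid\xi$ by $1/\Norm(\ee)$. This gives a number $\overline Z$. With $\lambda=\log(99/82)$, the prime ideal theorem shows that
\begin{equation}\label{eq:Zbar}
\overline Z=\frac{\lambda^4}{24}-\frac{4\lambda^5}{120}+o(1)>4\cdot10^{-5}.
\end{equation}

Let $U(\xi)=(\sum_{\ee\mid\xi}\lambda_\ee)^2$ be Selberg's weight \cite[Chapter~6]{IK}, supported on squarefree products $\ee$ of primes of $\mathcal Q$ with $\Norm(\ee)\leq X^{n/5}$. Thus $\lambda_\OO=1$, $|\lambda_\ee|\leq1$, and $\overline U=\sum_{\ee,\ee'}\lambda_\ee\lambda_{\ee'}/\Norm(\ee\cap\ee')$ satisfies
\[
\overline U^{-1}=\sum_\ee\prod_{\pp\mid\ee}\frac1{\Norm(\pp)-1}\geq\sum_{\Norm(\aaa)\leq X^{n/5}}\frac1{\Norm(\aaa)}\prod_{\substack{\pp\notin\mathcal Q\\ \Norm(\pp)\leq X^{n/5}}}\Bigl(1-\frac1{\Norm(\pp)}\Bigr).
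\]
Let $c_K$ be the residue of $\zeta_K$ at $1$ and $\gamma_0$ be Euler's constant. The last sum is asymptotic to $c_K\log X^{n/5}$. By Mertens' theorem for $K$ \cite{Rosen}, the last product is asymptotic to $(c_K\exp(\gamma_0)\log X^3)^{-1}$. Therefore
\begin{equation}\label{eq:Ubar}
\overline U\leq\frac{15\exp(\gamma_0)+o(1)}n<3\cdot10^{-5}.
\end{equation}

For $\beta\neq0$ we define
\[
\Phi(\beta)=W_1(\Delta_1\beta)W_2(\Delta_2\beta)\bigl(Z(\Delta_1\beta)-U(\Delta_2\beta)\bigr),\qquad\mu=\mu_1\mu_2(\overline Z-\overline U).
\]
Every factor of $\Phi$ is bounded, since only primes of norm at least $X^{0.1}$ occur. By \eqref{eq:Zbar} and \eqref{eq:Ubar}, $\mu$ is positive and $\mu\asymp1$. If $\Phi(\beta)>0$, then $0\leq U<Z\leq1$. This gives (ii), because $U(\xi)=1$ when $\xi$ has no prime factor in $\mathcal Q$.

\subsection{A Dispersion Estimate}

\begin{lem}\label{lem:dispersion}
Let $(i,j,A)$ be $(2,1,Z)$ or $(1,2,U)$. For every cell $\mathcal B$,
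\[
\sum_{\beta\in\mathcal B}\bigl(W_i(\Delta_i\beta)-\mu_i\bigr)W_j(\Delta_j\beta)A(\Delta_j\beta)\lap X^{n-1-\delta}.
\]
\end{lem}

\begin{proof}
For each product $\pp_1\pp_2$ with $\pp_l\in\mathcal P_{j,l}$, choose one generator $e$ whose archimedean absolute values are all $\asymp\Norm(e)^{1/n}$. The function $A$ and the other factors of $W_j$ do not involve these primes. Hence $W_j(\xi)A(\xi)=\sum_{e\nu=\xi}A'(\nu)$ for a bounded function $A'$.

Define $\Theta$ on $\OO$ by $\Theta(\Delta_j\beta)=W_i(\Delta_i\beta)-\mu_i$ for $\beta\in\mathcal B$, and by $\Theta=0$ elsewhere. It suffices to bound the part $\Sigma$ of the sum with $E\leq\Norm(e)<2E$, where $X^{1.04}\leq E\leq X^{1.1}$. In this part $|\nu|\leq N$, with $N\asymp XY^2E^{-1/n}$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\Sigma^2\ll N^n\sum_{e,e'}\sum_{\nu\in\OO}\Theta(e\nu)\Theta(e'\nu).
\end{equation}
The terms with $e=e'$ contribute $\ll N^n\#\mathcal B\lap X^{2n-1}/E\leq X^{2n-2.04}$.

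Now fix $e\neq e'$. An automorphism fixing $e/e'$ must fix each split prime in its numerator, because the two ranges of norms are disjoint. So $e/e'$ has $n$ distinct conjugates. Let
\[
\Lambda=\{\nu\in\OO:e\nu,e'\nu\in\Delta_j\MM\},\quad L(\nu)=\Delta_i\Delta_j^{-1}(e\nu),\quad L'(\nu)=\Delta_i\Delta_j^{-1}(e'\nu).
\]
We check that Lemma~\ref{lem:level} applies to $L,L'$ with $\mathcal P=\bigcup_l\mathcal P_{i,l}$.

\emph{The lattice.} Put $\sigma=\sigma_j$ and $w=\Norm(u)^2/(u\sigma u)\in\OO$. The lattice $\Delta_j\MM$ is generated by vectors of length $\lap1$. Hence it has index $\lap1$ in $\{\xi\in\OO:\tr(w\xi)=0\}$. Let $\Pi\subset\OO$ be the primitive lattice of rank two containing $we$ and $we'$. Then $\Lambda$ has index $\lap1$ in the orthogonal complement of $\Pi$ in $\OO$ for the trace form. That complement has determinant $\asymp\det\Pi$. With $N_0=\max_e|we|\lap E^{1/n}$, we find that $\Lambda$ has rank $n-2$ and
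\[
\det\Pi\ll\det\Lambda\lap N_0^2.
\]
In particular $\lambda_{n-2}(\Lambda)\lap E^{2/n}$, and $V=N^{n-2}/\det\Lambda\geq X^{n-3.11}$.

There are $O(H^n)$ primitive lattices of rank two with determinant in $[H,2H)$ \cite{Schmidt}. One that contains two independent vectors of length at most $N_0$ contains $O(N_0^2/H)$ such vectors, by \eqref{eq:ball}. Summing over dyadic $H\leq N_0^2$ gives
\begin{equation}\label{eq:dets}
\sum_{e\neq e'}\frac1{\det\Lambda}\ll\sum_HH^{n-3}N_0^4\ll N_0^{2n-2}.
\end{equation}

\emph{Non-proportionality.} Write $\sigma_i=\sigma^k$, where $2\leq k\leq n-2$ and $(k,n)=1$, and put $I=\{0,\dots,k-1\}\subset\ZZ/n$. Set $e_l=\sigma^le$, $e'_l=\sigma^le'$, and $\nu_l=\sigma^l(w\nu)$. In the coordinates $\nu_l$, the space $\Lambda\otimes K$ is defined by $\sum_le_l\nu_l=\sum_le'_l\nu_l=0$. Telescoping in \eqref{eq:Delta} gives
\[
L(\nu)=\frac{u\,\sigma^k(u)}{\Norm(u)^2}\sum_{l\in I}e_l\nu_l,
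\]
and likewise for $L'$. Up to scalars, conjugation replaces $I$ by a translate.

Suppose that two conjugates, with translates $I_1,I_2$, are proportional. We obtain an identity $x_le_l=y_le'_l$ for all $l$, in which $x$ and $y$ are constant on each of the at most four parts into which $I_1,I_2$ divide $\ZZ/n$. The ratios $e'_l/e_l$ are distinct. So $x=y=0$ on any part with more than one element, and there is such a part.

If both conjugates come from $L$, then $y$ is constant, so $y=0$ and $x=0$. But $x$ is a non-trivial combination of $\ONE_{I_1},\ONE_{I_2},1$. These are independent, since $I_1\neq I_2$ and $2k\neq n$. The same applies if both come from $L'$. In the mixed case, $x$ is a combination of $\ONE_{I_1},1$ and $y$ is a combination of $\ONE_{I_2},1$, and they are not both constant. They have the same non-empty zero set. So both are constant on their common support, which has $k$ or $n-k$ elements. This again contradicts the distinctness of the ratios.

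\emph{Non-vanishing modulo $\pp$.} Let $\pp\in\mathcal P$ have norm $p$. Then $p$ divides neither $\Norm(wee')$ nor the index of $\Lambda$ considered above. So the vectors $(\nu_l\bmod\pp)$, $\nu\in\Lambda$, form a subspace of $\FF_p^n$ of dimension $n-2$. If $L(\Lambda)\subset\pp$, then the vectors $(e_l)$, $(\ONE_I(l)e_l)$, $(e'_l)$ are dependent modulo $\pp$. The first two are independent, so $e'_l/e_l\bmod\pp$ is constant on $I$ and on its complement. Hence $\pp$ divides $n-2$ of the conjugates of $e\,\sigma e'-e'\sigma e$. This element is non-zero and has norm $O(E^2)$, which is less than $p^{n-2}$, a contradiction. The argument for $L'$ is the same.

\emph{Conclusion.} The inner sum in \eqref{eq:CS} is the sum of
\[
\bigl(W_i(L\nu)-\mu_i\bigr)\bigl(W_i(L'\nu)-\mu_i\bigr)
\]
over at most $Y^n$ sets $\mathcal A$ as in Lemma~\ref{lem:level}. Two ideals of $\mathcal D_i$ have a product of norm at most $X^{n-3.12}\leq VX^{-0.01}$. We expand and apply that lemma with $\kappa=0.01$. The main terms cancel, leaving $\lap VX^{-\delta}$. By \eqref{eq:dets}, the terms with $e\neq e'$ contribute $\lap(NN_0)^{2n-2}X^{-\delta}\lap X^{2n-2-\delta}$ to \eqref{eq:CS}.
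\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}(i)]
Lemma~\ref{lem:dispersion} shows that, up to an acceptable error,
\[
\sum_{\beta\in\mathcal B}\Phi(\beta)=\mu_2\sum_{\beta\in\mathcal B}(W_1Z)(\Delta_1\beta)-\mu_1\sum_{\beta\in\mathcal B}(W_2U)(\Delta_2\beta).
\]
The functions $W_1Z$ and $W_2U$ are sums, with bounded coefficients, over squarefree divisors of norm at most $X^{0.9n}$. By Lemmas~\ref{lem:Delta} and~\ref{lem:level} with $\Lambda=\MM$, the two sums are $\mu_1\overline Z\,\#\mathcal B$ and $\mu_2\overline U\,\#\mathcal B$, with errors $\lap X^{n-1-\delta}$.
\end{proof}

\section{Cancellation Along Closed Walks}\label{sec:walks}

Let
\[
\mathcal Z=\{\beta+tu:\beta\in\MM,\ |\beta|\leq4XY,\ t\in\ZZ,\ |t|\leq2X\},
\]
and extend $\Phi$ to $\mathcal Z$ by $\Phi(\beta+tu)=\Phi(\beta)$. Put $T=\lfloor X/Y\rfloor$, write $\EE_t$ for the average over $1\leq t\leq T$, and define $h(\alpha)=\EE_t\,g(\alpha+tu)$. The aim of this section is the following estimate.

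\begin{prop}\label{prop:walks}
We have $\displaystyle\sum_{\alpha\in\mathcal Z,\ \Phi(\alpha)>0}h(\alpha)^2\lap X^{n-\delta}$.
\end{prop}

\subsection{Labels}
Put $Q(\alpha)=\prod_i\Norm(\Delta_i\alpha)$. Call $\alpha\in\mathcal Z$ \emph{clean} if $\Norm(\Delta_i\alpha)\geq X^{n-0.01}$ for each $i$ and the squarefull part of $Q(\alpha)$ is at most $X^{0.01}$. Compare the next lemma with \cite[Section~3]{KM}.

\begin{lem}\label{lem:clean}
The number of points of $\mathcal Z$ that are not clean is $\lap X^{n-\delta}$.
\end{lem}

\begin{proof}
We show that $\lap X^{n-1-\delta}$ non-zero values of $\beta$ are involved. If the norm of $\Delta_i\beta$ is too small, then some archimedean absolute value of $\Delta_i\beta$ is below $X^{1-0.01/n}$. All absolute values of the non-zero integer $\Delta_i\omega_2$ are $\gg Y^{-O(1)}$. So one coordinate of $\beta$ is confined to an interval of length $\lap X^{1-0.01/n}$ once the others are fixed.

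The multiples of an ideal $\fg$ are $\gg\Norm(\fg)^{1/n}$ apart, and $\Delta_i\MM$ lies in a hyperplane. So $\fg\mid\Delta_i\beta$ holds for $\lap X^{n-1}\Norm(\fg)^{-1+1/n}$ non-zero $\beta$. Let $g_i$ be the squarefull part of $\Norm(\Delta_i\beta)$. Since $1-1/n>1/2$, summing over $\fg$ of squarefull norm lets us assume that $g_i\leq X^{0.001}$. This finishes the case $\ell=1$.

For $\ell=2$, let $g_0$ be the greatest common divisor of the two squarefree numbers $\Norm(\Delta_i\beta)/g_i$. If $g_0>X^{0.001}$, then for some $\gamma\in G$ the elements $\Delta_1\beta$ and $\gamma\Delta_2\beta$ have a common divisor of squarefree norm at least $X^{0.001/n}$. Making it prime to $\Delta_1b_1$ loses a factor $\lap1$, and Lemma~\ref{lem:gcd} applies. Otherwise the squarefull part of $Q$ is at most $(g_0g_1g_2)^2\leq X^{0.01}$.
\end{proof}

Let $\alpha$ be clean, and let $p$ be a prime that divides $Q(\alpha)$ exactly once, is unramified, and does not divide $2\Norm(u)$. There is a unique pair $(i,\pp)$ with $\pp\mid p$ and $\pp\mid\Delta_i\alpha$, and $\pp$ is split. Define $z\in\FF_p$ by $\alpha+zu\equiv0\bmod\pp$. We call $(p,z)$ a \emph{label} of $\alpha$, and write $\LL(\alpha)$ for the set of labels. For a set $a$ of labels, put
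\[
\|a\|=\sum_{(p,z)\in a}\frac{\log p}{\log X},\qquad\chi_a(t)=\prod_{(p,z)\in a}\leg{t-z}p.
\]
We call $\|a\|$ the \emph{mass} of $a$. The labels coming from each $\Delta_i\alpha$ have mass in $[n-0.03,n+0.01]$. There are at most $X^{2y}$ sets of labels with distinct primes and mass at most $y$. Lemma~\ref{lem:line} now reads
\begin{equation}\label{eq:labels}
g(\alpha+tu)=\ONE_{I_\alpha}(t)\psi_\alpha(t)\chi_{\LL(\alpha)}(t),
\end{equation}
where $\psi_\alpha$ takes values in $\{0,\pm1\}$ and has period at most $X^{0.02}$.

A label records two congruences for $\alpha$. Consequently labels of mass just over $n/2$ almost determine the point.

\begin{lem}\label{lem:rigid}
Let $\mathcal U$ be contained in the union of the label sets of $O_n(1)$ clean points. Let $\mathcal Y(\mathcal U)$ be the set of clean $\alpha$ with $\|\LL(\alpha)\cap\mathcal U\|\geq(n+1)/2$. Then $\#\mathcal Y(\mathcal U)\lap1$.
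\end{lem}

\begin{proof}
We have $\#\mathcal U\ll\log X/\log\log X$. So there are at most $(2n+1)^{\#\mathcal U}\lap1$ ways to specify $\LL(\alpha)\cap\mathcal U$ together with the pair $(i,\pp)$ for each of its labels. For each such label, $\pp$ divides both $\alpha+zu$ and $\Delta_i(\alpha+zu)$, hence also $\sigma_i(\alpha+zu)$. Thus $\alpha\equiv-zu\bmod\pp\,\sigma_i^{-1}\pp$. This determines $\alpha$ modulo an ideal of norm at least $X^{n+1}$. A difference of two points of $\mathcal Z$ has norm $\lap X^n$, so $\alpha$ is determined.
\end{proof}

\subsection{Characters with Small Prime Factors}
We need the following case of the method of \cite{HB,GR}.

\begin{lem}\label{lem:vdC}
Let $r\geq1$ and let $p\in[X^{0.1},X^{0.99}]$ be prime. Let $P\in\FF_p[t]$ be a product of at most $r$ linear factors and have a simple root. Let $\psi_1,\dots,\psi_r:\ZZ\to[-1,1]$ have periods $q_1,\dots,q_r\leq X^{0.99}$ prime to $p$. For every interval $I$ of length at most $X$,
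\[
\sum_{t\in I}\leg{P(t)}p\psi_1(t)\cdots\psi_r(t)\ll_rX^{1-2^{-r}/1000}.
\]
\end{lem}

\begin{proof}
Put $H=\lfloor X^{0.001}\rfloor$. Replacing $t$ by $t+\sum_jh_jq_j$ and averaging over $1\leq h_j\leq H$ changes the sum by $O_r(X^{0.991})$. For fixed $t$, the factor $\psi_j$ does not depend on $h_j$. So $r$ applications of Cauchy--Schwarz bound the $2^r$-th power of this average by
\[
B(t)=\EE_{h^{(0)},h^{(1)}}\prod_{\iota\in\{0,1\}^r}\leg{P\bigl(t+\sum_jh_j^{(\iota_j)}q_j\bigr)}p\geq0.
\]
By H\"older's inequality, it suffices to show that $B$ has mean $O_r(1/H)$ modulo $p$.

The terms with $h_j^{(0)}=h_j^{(1)}$ for some $j$ contribute $O_r(1/H)$. For the others, let $o:\FF_p\to\FF_2$ be the parity of the order of vanishing of $P$, which is not constant. Since $p$ is odd, $o(t)+o(t+y)$ is non-constant whenever $o$ is non-constant and $y\neq0$. Applying this $r$ times shows that the product of the shifted polynomials has a root of odd multiplicity. Weil's bound then gives a mean of $O_r(p^{-1/2})$.
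\end{proof}

\subsection{Proof of Proposition~\ref{prop:walks}}
We first treat $\ell=2$. For each clean $\alpha$ with $\Phi(\alpha)>0$, fix $\dd_1\in\mathcal D_1$, $\dd_2\in\mathcal D_2$, four primes of $\mathcal R$, and $\qq\in\mathcal Q$ as in Proposition~\ref{prop:weight}(ii). All the primes involved have norm at least $X^{0.1}$, so they give labels. Call the labels from $\dd_1$, $\dd_2$, and the four primes \emph{marked}. There are $2m+4$ of them, and their primes lie in $[X^{0.1},X^{0.99}]$.

Let $c(\alpha)$ consist of the label from $\qq$. Let $a(\alpha)$ and $b(\alpha)$ consist of the remaining unmarked labels from $\Delta_1\alpha$ and $\Delta_2\alpha$, respectively. By \eqref{eq:sizes},
\begin{equation}\label{eq:masses}
\tfrac n2-2.43\leq\|a\|\leq\tfrac n2-1.69,\quad\tfrac n2+1.53\leq\|b\cup c\|\leq\tfrac n2+1.59,\quad3\leq\|c\|\leq\tfrac n5.
\end{equation}
In particular, both $a\cup c$ and $b\cup c$ have mass above $(n+1)/2$.

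Let $\delta_0>0$ be sufficiently small in terms of $n$. For $X^3\leq M\leq X^{n/5}$, let $\mathcal E$ be the set of these $\alpha$ with $M\leq\Norm(\qq)<2M$ and $|h(\alpha)|\geq X^{-\delta_0}$. By Lemma~\ref{lem:clean}, it suffices to show that $\#\mathcal E<X^{n-0.01}$. Suppose not.

For $\alpha\in\mathcal E$, let $S_\alpha(t)$ be the product of $\pm\ONE_{I_\alpha}(t)\psi_\alpha(t)$ and the characters of the marked labels. By \eqref{eq:labels}, we can choose the sign so that
\begin{equation}\label{eq:bias}
\EE_t\,S_\alpha(t)\chi_{a(\alpha)}(t)\chi_{b(\alpha)}(t)\chi_{c(\alpha)}(t)\geq X^{-\delta_0}.
\end{equation}

\emph{Step 1: pairs.} Let $\mathcal E_c$ be the fibre of $c(\cdot)$ over $c$ in $\mathcal E$. Choose $\alpha$ uniformly from $\mathcal E$, and then $\alpha'$ uniformly from $\mathcal E_{c(\alpha)}$. The law of $(\alpha,\alpha')$ is symmetric. Hence so is the joint law of the two \emph{states}
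\[
v=(a(\alpha),b(\alpha')),\qquad v'=(a(\alpha'),b(\alpha)).
\]
Let $\pi$ be the law of $v$. By \eqref{eq:masses}, there are $O(M^2)$ values of $c$ and at most $X^{2n-0.2}M^{-2}$ states. Call a pair \emph{typical} if
\[
\#\mathcal E_{c(\alpha)}\geq X^{n-0.02}M^{-2},\qquad\pi(v)\geq M^2X^{-2n+0.19},\qquad\alpha'\notin\mathcal Y(\LL(\alpha)).
\]
By the counts just given, each of the first two conditions fails with probability $O(X^{-0.01})$. So does the third, by the first condition and Lemma~\ref{lem:rigid}. For a typical pair,
\begin{equation}\label{eq:spread}
\Pr(\alpha,\alpha'\mid v)=\frac1{\#\mathcal E\cdot\#\mathcal E_{c(\alpha)}\cdot\pi(v)}\leq X^{-0.16}.
\end{equation}

\emph{Step 2: removing the unmarked labels.} Put $\varphi_t(a,b)=\chi_a(t)\chi_b(t)$. Define an operator on $L^2(\pi)$ by
\[
(A_t\varphi)(v)=\EE\bigl[S_\alpha(t)S_{\alpha'}(t)\varphi(v')\mid v\bigr].
\]
It is self-adjoint by symmetry. Average \eqref{eq:bias} over $\alpha$ and apply Cauchy--Schwarz in $(t,c)$. This gives $X^{-2\delta_0}\leq\EE_t\langle\varphi_t,A_t\varphi_t\rangle$. Put $k=1000n$. As $k$ is even and $|\varphi_t|\leq1$, the spectral theorem and Jensen's inequality give
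\begin{equation}\label{eq:power}
X^{-2k\delta_0}\leq\EE_t\langle\varphi_t,A_t^k\varphi_t\rangle.
\end{equation}

Define a random walk $\mathcal W$ as follows. Choose $v_0$ with law $\pi$. For $j=1,\dots,k$, choose a pair $(\alpha_j,\alpha'_j)$ from the law of Step~1 conditioned on $v=v_{j-1}$, and let $v_j$ be its state $v'$. Each pair then has the law of Step~1. The right side of \eqref{eq:power} is the expectation of
\[
\EE_t\,\varphi_t(v_0)\varphi_t(v_k)S_{\mathcal W}(t),\qquad S_{\mathcal W}=\prod_{j=1}^kS_{\alpha_j}S_{\alpha'_j}.
\]
Let $\mathcal W^*$ be a second copy of the walk with the same endpoints, conditionally independent of $\mathcal W$ given $(v_0,v_k)$. Cauchy--Schwarz in $(t,v_0,v_k)$ gives
\begin{equation}\label{eq:closed}
X^{-4k\delta_0}\leq\EE_{\mathcal W,\mathcal W^*}\EE_t\,S_{\mathcal W}(t)S_{\mathcal W^*}(t).
\end{equation}

\emph{Step 3: few steps are predictable.} Let $\mathcal U_j$ be the set of all labels of the points of $\mathcal W^*$ and of the first $j-1$ pairs of $\mathcal W$. Call step $j$ \emph{forced} if its pair is typical and has a member in $\mathcal Y(\mathcal U_j)$.

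For the moment, fix $\mathcal W^*$ and give $\mathcal W$ its unconditioned law. Condition on the first $j-1$ steps. The state $v_{j-1}$ together with $\alpha_j$ determines $b(\alpha'_j)\cup c(\alpha'_j)$. The same state together with $\alpha'_j$ determines $a(\alpha_j)\cup c(\alpha_j)$. By \eqref{eq:masses} and Lemma~\ref{lem:rigid}, either member of the pair therefore leaves $\lap1$ choices for the other. So $\lap1$ pairs make step $j$ forced. By \eqref{eq:spread}, it is forced with probability at most $X^{-0.1}$. It follows that at least $k/20$ steps are forced with probability at most $2^kX^{-k/200}=2^kX^{-5n}$.

Now return to the joint law. There are at most $X^{4n}$ values of $(v_0,v_k)$. Those of probability below $X^{-4n-1}$ thus have total probability at most $X^{-1}$. For the other values, the joint law of $(\mathcal W,\mathcal W^*)$ is at most $X^{4n+1}$ times the product law. Hence, with probability $1-O(X^{-0.01})$, every pair of $\mathcal W$ is typical and fewer than $k/20$ steps are forced.

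\emph{Step 4: a marked label survives.} Assume that this event holds. List the labels of $\alpha_1,\alpha'_1,\dots,\alpha_k,\alpha'_k$ in order. Their total mass, with multiplicity, is at least $k(4n-1)$. Call an entry a \emph{repeat} if the same label occurs earlier in the list or in $\mathcal W^*$.

In a step that is not forced, each of the two points shares mass less than $(n+1)/2$ with $\mathcal U_j$. They also share mass less than $(n+1)/2$ with each other, since the pair is typical. A forced step has total mass at most $4n+1$. So the repeats have mass at most
\[
\frac{3k(n+1)}2+\frac{k(4n+1)}{20}\leq k(1.7n+2).
\]
Delete each repeat, and also the first occurrence in the list of each repeated label. Entries of mass at least $k(0.6n-5)>0$ remain. Thus some label $(p,z)$ of $\mathcal W$ occurs exactly once among the $4k$ points of the two walks.

This label is marked. Indeed, the set $c$ occurs in both points of a pair, the sets forming $v_1,\dots,v_{k-1}$ occur in two consecutive steps, and the sets forming $v_0$ and $v_k$ occur in $\mathcal W^*$.

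The characters modulo $p$ in $S_{\mathcal W}S_{\mathcal W^*}$ therefore multiply to $\leg{P(t)}p$, where $z$ is a simple root of $P$. The other factors are the indicator of an interval and functions with periods at most $X^{0.99}$ and prime to $p$. Lemma~\ref{lem:vdC} applies with $r=4k(2m+5)$, which depends only on $n$. So the right side of \eqref{eq:closed} is $O(X^{-0.01}+YX^{-2^{-r}/1000})$. This is a contradiction when $\delta_0$ and $\epsilon_0$ are small enough.

\emph{The case $\ell=1$.} Mark the labels from $\dd_1$, and let $c(\alpha)$ consist of all the others. Then $\|c\|\leq1.21$, so $c$ takes at most $X^{2.42}$ values. Define $\mathcal E$ and $S_\alpha$ as above, without the condition on $\qq$, and suppose that $\#\mathcal E\geq X^{n-0.01}$. For the random pair of Step~1, Cauchy--Schwarz gives $X^{-2\delta_0}\leq\EE\,\EE_t\,S_\alpha(t)S_{\alpha'}(t)$.

Since $n\geq3$, with probability $1-O(X^{-0.1})$ we have $\#\mathcal E_{c(\alpha)}\geq X^{0.4}$ and $\alpha'\notin\mathcal Y(\LL(\alpha))$. As $n-0.03>(n+1)/2$, the point $\alpha'$ then has a label that $\alpha$ lacks, and that label is marked. Lemma~\ref{lem:vdC} again gives a contradiction. \qed

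\section{Sums of Type I and Type II}\label{sec:sums}

\subsection{Proof of Theorem~\ref{thm:linear}}\label{sec:boxes}
It remains to choose the direction. Put $J=\lfloor Y^{1/n^2}\rfloor$ and
\[
u_j=\omega_1+j\omega_2+\dots+j^{n-1}\omega_n\qquad(1\leq j\leq J).
\]
Then $|u_j|\leq Y$, and any $n$ of these vectors have a non-zero determinant of size at most $Y^{1/2}$. Let $\mathfrak M\subset(\RR/\ZZ)^n$ be the set of $\xi$ for which $\xi\cdot u_j$ is within $J/T$ of an integer for at least $n$ values of $j$. Its measure is at most $J^n(2J/T)^n\lap X^{-n}$. By Cramer's rule, a difference of two elements of $\mathfrak M$ is within distance $\lap X^{-1}$ of a rational point with common denominator at most $Y$.

Write $\mathrm e(y)=\exp(2\pi iy)$ and $\widehat g(\xi)=\sum_\alpha g(\alpha)\mathrm e(-\xi\cdot\alpha)$. For the direction $u_j$, we have $\widehat h(\xi)=\widehat g(\xi)\,\EE_t\,\mathrm e(t\xi\cdot u_j)$. Outside $\mathfrak M$,
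\[
\sum_{j\leq J}|\EE_t\,\mathrm e(t\xi\cdot u_j)|^2\leq n-1+J(2J)^{-2}\leq n.
\]
By Parseval's identity, we can therefore choose $u=u_j$ so that $h=h_1+h_2$, where
\[
h_1(\alpha)=\int_{\mathfrak M}\widehat h(\xi)\mathrm e(\xi\cdot\alpha)\,d\xi,\qquad\sum_\alpha|h_1|^2\ll X^n,\qquad\sum_\alpha|h_2|^2\ll X^n/J.
\]

The function $h$ is supported on $\{|\alpha|\leq2X\}\subset\mathcal Z$, so
\[
\mu\sum_\alpha h^2=\sum_{\mathcal Z}\Phi h^2-\sum_{\mathcal Z}(\Phi-\mu)h^2.
\]
By Proposition~\ref{prop:walks}, the positive terms of the first sum on the right contribute $\lap X^{n-\delta}$. In the second sum, replacing $h^2$ by $|h_1|^2$ costs $O(X^nJ^{-1/2})$, by Cauchy--Schwarz. Since $\int_{\mathfrak M}|\widehat h|\lap1$, what remains is
\[
\lap X\sup_{\xi,\xi'\in\mathfrak M}\Bigl|\sum_{\beta\in\MM,\ |\beta|\leq4XY}(\Phi(\beta)-\mu)\,\mathrm e((\xi-\xi')\cdot\beta)\Bigr|.
\]
Split $\beta$ into classes modulo the denominator of the rational point near $\xi-\xi'$. Partial summation and Proposition~\ref{prop:weight}(i) then bound this by $\lap X^{n-\delta}$.

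For small $\epsilon_0$ we conclude that $\sum_\alpha h^2\ll X^nJ^{-1/2}$. Finally, $\sum_\alpha g=\sum_\alpha h\ll X^nJ^{-1/4}$ by Cauchy--Schwarz. \qed

\subsection{Sums over Ideals}
We now follow the reductions in \cite{FIMR,KM}. Choose two split primes in each narrow ray class modulo $f$, all with distinct norms prime to $\Norm(\cc)$. Let $f_1$ be the product of these norms, $f$, and the absolute discriminant of $K$. For $\aaa\in\CC$ prime to $f_1$, put $s_\aaa=[\alpha]$, with $\alpha$ as in Definition~\ref{defn:spin}. Put $s_\aaa=0$ for other $\aaa$.

\begin{prop}\label{prop:ideals}
The sequence $s_\aaa$ satisfies \eqref{eq:typeI} with $\theta_1=\vartheta/(3n^2)$ and \eqref{eq:typeII} with $\theta_2=1/(6n)$.
\end{prop}

\begin{proof}
The totally positive units congruent to $1$ modulo $f$ form a torsion-free group. It has a conical fundamental domain whose part of norm at most $1$ is bounded and has Lipschitz boundary \cite[Chapter~VI, \S3]{Lang}. We choose all generators in this domain.

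For \eqref{eq:typeI}, take $X\asymp x^{1/n}$ and $H=X^{\vartheta/(3n)}$. The trivial bound suffices if $\Norm(\mm)>H$. Otherwise the arithmetic conditions on $\alpha$ are congruences modulo $q=f_1\Norm(\mm\cc)\ll H$. Cover the region by $O(H^n)$ disjoint cubes of side $X/H$. Those meeting the boundary contain $O(X^n/H)$ points. By Theorem~\ref{thm:linear}, the others contribute $O(H^{2n}X^{n-\vartheta})$, which is also $O(X^n/H)$.

For \eqref{eq:typeII}, we may take $\aaa,\bb$ prime to $f_1$ and in fixed ray classes with product $\CC$. Choose distinct representatives $\mathfrak A,\mathfrak B$ such that $\aaa\mathfrak A=(\alpha)$ and $\bb\mathfrak B=(\beta)$, with $\alpha,\beta\succ0$ congruent to $1$ modulo $f$. Then $s_{\aaa\bb}=[\alpha\beta\zeta]$ for a fixed generator $\zeta$ of $\cc(\mathfrak{AB})^{-1}$. Expand each symbol $\leg{\sigma_i(\alpha\beta\zeta)}{\aaa\bb\cc}$ and use reciprocity. This shows that $s_{\aaa\bb}$ is a bounded function of $\aaa$, times a bounded function of $\bb$, times
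\[
\Psi(\alpha,\beta)=\prod_{i=1}^{\ell}\leg{\alpha}{\sigma_i(\beta)\sigma_i^{-1}(\beta)}=\Psi(\beta,\alpha).
\]

Call the bilinear sum $\Sigma$, and assume by symmetry that $x\geq y$. Apply H\"older's inequality in $\beta$ with exponent $k=3n$. Combine the $k$ copies of $\alpha$ into their product $\xi$, and apply Cauchy--Schwarz in $\xi$. We obtain
\[
|\Sigma|^{2k}\ll y^{2k-2}x^{k+\epsilon}\sum_{\beta,\beta'}\Bigl|\sum_\xi\Psi(\xi,\beta\beta')\Bigr|,
\]
where $\xi$ runs over a cube in $\OO$ of side $\asymp x^3$.

The summand has period $\Norm(\beta\beta')\ll y^2$. It is a non-principal character unless $\Norm(\beta\beta')$ is squarefull, because the automorphisms $\sigma_i^{\pm1}$ are distinct. In the non-principal case the inner sum is $O(x^{k-3}y^2)$. There are $O(y^{1+\epsilon})$ other pairs. Hence $|\Sigma|^{2k}\ll y^{2k-1}x^{2k+2\epsilon}$, as required.
\end{proof}

\section{Proof of Main Results}

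\begin{proof}[Proof of Theorems~\ref{thm:two} and~\ref{thm:one}]
Take $\sigma_1=\sigma^{-1}$ and, if $\ell=2$, $\sigma_2=\tau^{-1}$. Propositions~\ref{prop:sieve} and~\ref{prop:ideals} give both estimates, since only finitely many primes divide $f_1$. The spins are $\pm1$ at all but finitely many split primes of $\CC$, and the other primes have density zero. For $\varepsilon,\varepsilon'\in\{\pm1\}$, sum
\[
\tfrac14(1+\varepsilon\spin(\pp,\sigma))(1+\varepsilon'\spin(\pp,\tau))
\]
over $\pp\in\CC$. The prime ideal theorem for ray classes gives the density $1/4$.
\end{proof}

Let $\Gamma$ contain one element of each pair $\{\sigma,\sigma^{-1}\}$ of generators, so that $\#\Gamma=\phi(n)/2$. By Theorem~\ref{thm:two}, the functions $\spin(\cdot,\sigma)$, $\sigma\in\Gamma$, become orthonormal as $x\to\infty$, for the uniform measure on the primes of $\CC$ of norm at most $x$.

\begin{proof}[Proof of Corollary~\ref{cor:tuples}]
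For non-empty $I\subset\{1,\dots,k\}$, let $m_I$ be the mean of $\prod_{i\in I}\spin(\pp,\sigma_i)$. Cauchy--Schwarz and Parseval's identity on $\{\pm1\}^k$ give $D_x(\boldsymbol\sigma)^2\leq\sum_Im_I^2+o(1)$. Fix $i\in I$ and all entries of $\boldsymbol\sigma$ except $\sigma_i$. Bessel's inequality, applied to $\Gamma$ and to $\Gamma^{-1}$, gives $\sum_{\sigma_i}m_I^2\leq2+o(1)$. Now average over $\boldsymbol\sigma$ and sum over $I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramified}]
Let $h^+$ be the narrow class number. In \cite{CMM}, the spin of $\pp$ is $\leg{\varpi}{\sigma\pp}$, where $\varpi\succ0$ generates $\pp^{h^+}$. It is proved in \cite[Section~3]{CMM} that $\pp$ splits in $K(\sigma\pp)$ exactly when this spin is $1$, and that $p\in F$ exactly when all the spins of $\pp$ are $1$.

Fix a narrow ray class $\CC$ modulo $8$. As $h^+$ is odd, $\CC$ arises in Definition~\ref{defn:spin} with $\cc$ the square of an odd split prime. If $\pp\cc=(\alpha)$ with $\alpha\succ0$, then $\alpha^{h^+}/\varpi$ is a square, because totally positive units are squares. So the two definitions of spin agree for $\pp\nmid\Norm(\cc)$. By reciprocity, $\spin(\pp,\sigma)\spin(\pp,\sigma^{-1})$ is constant on these split primes of $\CC$. Hence the primes above $R$ fill out a non-empty union of ray classes, up to a set of density zero.

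Part (i) now follows by summing Theorem~\ref{thm:two} over ray classes. For (ii), the function
\[
\Bigl(1+\sum_{\sigma\in\Gamma}\spin(\pp,\sigma)\Bigr)^2
\]
has mean $1+\#\Gamma$ on each ray class, by Theorems~\ref{thm:two} and~\ref{thm:one}. It equals $(1+\#\Gamma)^2$ when $p\in F$. So the upper density of $F$ in $R$ is at most $1/(1+\#\Gamma)=2/(\phi(n)+2)$.
\end{proof}

\end{document}
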